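\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\uu}{\mathbf u}
\newcommand{\lo}{\mathbf l}
\newcommand{\dg}{\mathbf a}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\ssum}{\mathop{\sum\nolimits^*}}
\let\ve=\varepsilon
\let\ol=\overline
\let\vp=\varphi

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Mixed moments with an arbitrary twist]{Mixed moments of $L$-functions with an arbitrary twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic or Maa\ss\ Hecke cusp form of level $1$. We evaluate the average of $L(\frac12,f\otimes\chi)L(\frac12,\ol\chi)^2\chi(\ol ab)$ over the primitive characters to any modulus $q\not\equiv2\pmod 4$, with a power-saving error term that is uniform in all $a,b$ coprime to $q$. The formula of Tang and Wu saves a power only for $a,b<q^{1/6}$. For $a,b\le q^{1-\ve}$ our main term is the usual diagonal one, and this range is best possible in general.
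\end{abstract}
\maketitle

\section{Introduction}

\subsection{Twisted mixed moments}
Degree four is the largest degree in which moments of $L$-functions twisted by the characters to a single modulus are known with a power saving. The fourth moment of Dirichlet $L$-functions was evaluated by Young \cite{You11} for primes and by Wu \cite{Wu23} for general moduli. The product of two twisted cuspidal $L$-functions is treated in \cite{BM15,KMS17,MQW25,Pas25,BP26}.

This paper concerns the mixed case. Let $f$ be a cuspidal Hecke eigenform of level $1$, with Hecke eigenvalues $\lambda(n)$ and root number $\ve(f)$. For $q\not\equiv2\pmod4$ and $(ab,q)=1$, put
\[
M_{f,E}(q;a,b)=\frac1{\vp^*(q)}\ssum_{\chi\bmod q}L(\tfrac12,f\otimes\chi)L(\tfrac12,\ol\chi)^2\chi(\ol ab),
\]
where the sum is over the $\vp^*(q)$ primitive characters. The twist $\chi(\ol ab)$ is needed to insert a mollifier or an amplifier, and to pass to subfamilies of characters.

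For $q$ prime and $a=b=1$, Blomer, Fouvry, Kowalski, Michel and Mili\'cevi\'c \cite{BFK+17} obtained the error term $O(q^{-1/68+\ve})$. It was sharpened by Shparlinski \cite{Shp19} and by Khan and Zhang \cite{KZ23}. Tang and Wu \cite[Theorem 1.1]{TW25} treated all moduli and all coprime $a,b\le q$, with the error term
\begin{equation}\label{eqTW}
O\Big(q^{-\frac1{20}+\ve}a^{\frac3{10}}+q^{-\frac{1-2\theta_f}{22+16\theta_f}+\ve}b^{\frac{3+2\theta_f}{11+8\theta_f}}\Big),
\end{equation}
where $\lambda(n)\ll\tau(n)n^{\theta_f}$. This is a saving only for $a,b<q^{1/6}$. For Maa\ss\ forms, where $\theta_f=7/64$, one needs $b<q^{25/206}$.

We remove all restrictions on the size of $a$ and $b$. Put $\iota=-1$ if $f$ is holomorphic and $\iota=1$ if $f$ is a Maa\ss\ form. For $(t,q)=1$ and $(u,v)=(uv,q)=1$, define
\begin{align}
\omega_q(t)&=\frac1{\vp^*(q)}\ssum_{\chi\bmod q}\chi(t)=\frac1{\vp^*(q)}\sum_{d\mid(q,t-1)}\mu\Big(\frac qd\Big)\vp(d),\label{eqomega}\\
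\mm_q(u,v)&=\frac{L(1,f)^2}{\zeta(2)\sqrt{uv}}\prod_{p\mid quv}\frac{(1-\lambda(p)p^{-1}+p^{-2})^2}{1-p^{-2}}\sum_{k\mid(uv)^\infty}\frac{\lambda(uk)\tau(vk)}k.\notag
\end{align}

\begin{theorem}\label{thmain}
There is an absolute constant $0<\eta<1/400$ such that, for every $q\not\equiv2\pmod4$ and all integers $a,b$ with $(ab,q)=1$,
\[
M_{f,E}(q;a,b)=\sum_{\substack{1\le u,v\le q^{1/100}\\(u,v)=(uv,q)=1}}\mm_q(u,v)\Big(\omega_q(bu\,\ol{av})+\ve(f)\,\omega_q(\iota bv\,\ol{au})\Big)+O(q^{-\eta}).
\]
The implied constant depends only on $f$.
\end{theorem}

The main term simplifies unless $a$ or $b$ is almost as large as $q$. Put $\delta_f=0$ if $f$ is holomorphic and $\delta_f=\ve(f)$ otherwise.

\begin{corollary}\label{cor1}
If in addition $(a,b)=1$ and $1\le a,b\le q$, then
\[
M_{f,E}(q;a,b)=\mm_q(a,b)+\delta_f\mm_q(b,a)+O\Big(q^{-\eta}+q^{\ve}\Big(\frac{\max(a,b)}q\Big)^{1/4}\Big).
\]
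\end{corollary}

This saves a power for $a,b\le q^{1-\ve}$, and the range cannot be enlarged to $a,b\le q$. For example, if $f$ is holomorphic and $q$ is prime, Theorem \ref{thmain} shows that $M_{f,E}(q;1,q-1)$ tends to $\ve(f)L(1,f)^2/\zeta(2)\ne0$.

Large twists arise when $\chi$ is restricted to a subgroup or a coset. Already a nontrivial cube root of unity modulo a prime $q$ has the form $\pm\ol ab$ only with $\max(a,b)\gg q^{1/2}$.

\begin{corollary}\label{cor2}
Fix an odd $r\ge1$. Let $q\equiv1\pmod r$ be prime, and let $\mathcal H$ be any coset of the subgroup of index $r$ in the character group modulo $q$. Then
\[
\frac r{\vp^*(q)}\ssum_{\chi\in\mathcal H}L(\tfrac12,f\otimes\chi)L(\tfrac12,\ol\chi)^2=(1+\delta_f)\frac{L(1,f)^2}{\zeta(2)}+O_r\big(q^{-\eta}+q^{-\frac1{5r}}\big).
\]
\end{corollary}

\begin{remark}
The improvement is in the uniformity. We have not computed $\eta$, which is very small and far from the expected value $\frac12-\ve$. For small $a,b$ the error term \eqref{eqTW} remains the better one. When the main term is smaller than $q^{-\eta}$, Theorem \ref{thmain} is a power-saving upper bound. No condition on $\ve(f)$ is needed, and $\theta_f$ plays no role.
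\end{remark}

\begin{remark}
The main term in Corollary \ref{cor1} differs in two respects from the one printed in \cite{TW25}. The Euler factors have exponents $2$ and $-1$, as \eqref{eqZ} requires. Also, for holomorphic $f$ it is not symmetric in $a$ and $b$. The symmetric expression comes from the characters for which the product of $L$-functions has root number $1$, and the other characters contribute as well when $a\neq b$.
\end{remark}

The proof reduces to sums of $\lambda(m)\tau(n)$ over $m\asymp M$, $n\asymp N$ with $\xi m\equiv n\pmod d$, where $d\mid q$ and $\xi$ is an arbitrary unit. We call such a sum balanced if neither $M$ nor $N$ is much larger than $q$.

For a typical $\xi$ and $M\approx N\approx q$, the spectral theory of shifted convolution sums gives nothing. This is the situation of the unipotent mixing problem of Blomer and Michel \cite{BMi23}, where sieve methods save a power of a logarithm. We write the sum as a correlation of two exponential sums $F$ and $G$, and shift along a direction in which $G$ has only polynomially many local patterns. The corresponding shifts of $F$ are almost independent, so a high moment shows that $F$ correlates with none of these patterns. This is a quantitative form of Furstenberg's disjointness of deterministic and independent processes \cite{Fur67}.

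The independence is an effective version of a theorem of Marklof and Str\"ombergsson \cite{MS03}. For two shifts it follows from the work of Lindenstrauss, Mohammadi and Wang \cite{LMW22}. A general theorem for any number of factors is sketched by Lindenstrauss, Mohammadi and Yang \cite{LMY26}. We deduce the case we need from the case of two factors, using Ratner's shearing property \cite{Rat83} and an almost orthogonality argument in the spirit of Venkatesh \cite{Ven10}.

The unbalanced terms lead to bilinear forms in Kloosterman sums whose lengths may be as large as $q^{1-\delta}$. We bound these for every modulus by the method of Bourgain and Gamburd \cite{BG08}. For prime moduli this approach goes back to Bourgain \cite{Bou12} and Shkredov \cite{Shk21}, and rests on Helfgott's theorem \cite{Hel08}. Zhang \cite{Zha26} has developed an expansion theory for $\SL_2(\Z/q\Z)$ with general $q$. The growth statement needed here has a short direct proof, because our sets contain many unipotent elements.

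\subsection{Notation}
The letter $\ve$ stands for a small positive number that may change from line to line. Implied constants may depend on $\ve$ and $f$, and $q$ is assumed large. The functions $W,W_1,W_2$ are smooth and supported in $[1,2]$. We write $\|x\|$ for the distance from $x$ to $\Z$, and
\[
\uu(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad \lo(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad \dg(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\]

\section{Background and auxiliary lemmas}

\subsection{Hecke eigenvalues}
Rankin--Selberg theory for the symmetric square of $f$ gives (cf.\ \cite{MSh83})
\begin{equation}\label{eq4}
\sum_{m\le x}\lambda(m)^4\ll x^{1+\ve}.
\end{equation}
Hence $\lambda(m)\ll m^{1/4+\ve}$, and $\sum_{k\le x}|\lambda(uk)|\ll u^{1/4}x(ux)^\ve$ by H\"older's inequality. Since $\min(M/u,N/v)\le(MN/uv)^{1/2}$, we get for $M,N\le q^3$
\begin{equation}\label{eqline}
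\frac1{\sqrt{MN}}\sum_{uk\le2M,\ vk\le2N}|\lambda(uk)|\tau(vk)\ll q^\ve\max(u,v)^{-1/4}.
\end{equation}
For $(u,v)=(uv,q)=1$, the series $Z_{u,v}(s)=\sum_{(k,q)=1}\lambda(uk)\tau(vk)k^{-s}$ equals
\begin{equation}\label{eqZ}
\frac{L(s,f)^2}{\zeta(2s)}\prod_{p\mid quv}\frac{(1-\lambda(p)p^{-s}+p^{-2s})^2}{1-p^{-2s}}\sum_{k\mid(uv)^\infty}\frac{\lambda(uk)\tau(vk)}{k^s}.
\end{equation}
If $u,v\le q$, it is holomorphic and $\ll q^\ve u^{1/4}(1+|s|)^{O(1)}$ for $\Re s\ge3/5$. In particular
\begin{equation}\label{eqm}
\mm_q(u,v)=(uv)^{-1/2}Z_{u,v}(1)\ll q^\ve\max(u,v)^{-1/4}.
\end{equation}

\subsection{Approximate functional equation}
For primitive $\chi$, the root number of the product $L(s,f\otimes\chi)L(s,\ol\chi)^2$ is $\ve(f)\chi(\iota)$; see \cite[Section 2]{BFK+17}. By \cite[Theorem 5.3]{IK04},
\begin{equation}\label{eqafe}
L(\tfrac12,f\otimes\chi)L(\tfrac12,\ol\chi)^2=\sum_{(mn,q)=1}\frac{\lambda(m)\tau(n)}{\sqrt{mn}}\big(\chi(m\ol n)+\ve(f)\chi(\iota\ol mn)\big)V_{\chi(-1)}\Big(\frac{mn}{q^2}\Big).
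\end{equation}
Here $V_{\pm1}(x)=\frac1{2\pi i}\int_{(2)}\gamma_{\pm}(s)x^{-s}\frac{ds}s$. The quotients of gamma factors $\gamma_\pm(s)$ are holomorphic for $\Re s>-\frac12$, decay exponentially in vertical strips, and satisfy $\gamma_\pm(0)=1$.

\subsection{The Voronoi formula}
For $(h,c)=1$ we have (see \cite[Lemma 2.3]{BFK+17} and \cite[Chapter 4]{IK04})
\begin{equation}\label{eqV}
\sum_m\lambda(m)e\Big(\frac{hm}c\Big)W\Big(\frac mM\Big)=\frac Mc\sum_\pm\sum_{m\ge1}\lambda(m)e\Big(\mp\frac{\ol hm}c\Big)\mathring W_\pm\Big(\frac{mM}{c^2}\Big),
\end{equation}
where $\mathring W_\pm(y)=\int W(x)\mathcal J_\pm(4\pi\sqrt{xy})\,dx$ with Bessel kernels $\mathcal J_\pm$ depending on $f$. The same formula holds for $\tau$, with its own kernels and the extra term $\frac Mc\int W(x)(\log(xM/c^2)+2\gamma)\,dx$. If $W^{(j)}\ll_jZ^j$ with $Z\ge1$, partial integration gives
\begin{equation}\label{eqH}
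|\mathring W_\pm(y)|+Z^{-1}|y\mathring W_\pm'(y)|\ll_Ay^{-\ve}(1+y/Z^2)^{-A}.
\end{equation}

\begin{lemma}\label{lemAP}
For such $W$, any $c\ge1$ and any integer $m_0$,
\[
\sum_{m\equiv m_0\ (\mathrm{mod}\ c)}\lambda(m)W(m/M)\ll(cZM)^\ve c^{1/2}Z^2.
\]
\end{lemma}
\begin{proof}
By additive characters and \eqref{eqV}, the sum is
\[
\frac1c\sum_{r\mid c}\frac Mr\sum_\pm\sum_m\lambda(m)S(m_0,\pm m;r)\mathring W_\pm\Big(\frac{mM}{r^2}\Big).
\]
Apply Weil's bound $S(m_0,\pm m;r)\ll(m,r)^{1/2}r^{1/2+\ve}$, the bound \eqref{eqH}, and the estimate $\sum_{m\le x}|\lambda(m)|(m,r)^{1/2}\ll x(xr)^\ve$, which follows from Cauchy's inequality.
\end{proof}

\subsection{Closed horocycles}
Let $\Gamma=\SL_2(\Z)$. We give $X=\Gamma\backslash\SL_2(\R)$ its Haar probability measure and the metric induced by a left-invariant Riemannian metric. Let $\|\phi\|_\Lip$ be the sum of $\sup|\phi|$ and the Lipschitz constant of $\phi$. This norm is submultiplicative, and right translation by $\uu(t)$ multiplies it by $O(1+t^2)$. By \cite{Rat87}, there is $0<c_0<\frac12$ such that
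\begin{equation}\label{eqmix}
\int_X\phi(x\uu(t))\psi(x)\,dx-\int_X\phi\int_X\psi\ll(1+|t|)^{-c_0}\|\phi\|_\Lip\|\psi\|_\Lip.
\end{equation}
The height of $\Gamma g$ is $\max_{\gamma\in\Gamma}\Im(\gamma gi)$. Its logarithm is Lipschitz, and the points of height greater than $R$ have measure $O(1/R)$.

\begin{lemma}\label{lemF}
There is a function $\phi$ on $X$ with $\int_X\phi=0$ and $\|\phi\|_\Lip\ll\|W_1\|_{C^4}$ such that, for all $M$ and $x$,
\[
F(x):=\frac1{\sqrt M}\sum_m\lambda(m)W_1\Big(\frac mM\Big)e(mx)=\phi(\uu(x)\dg(1/M)).
\]
\end{lemma}
\begin{proof}
The lift $f_0$ of $f$ to $X$ is bounded, Lipschitz and of mean zero. It has an expansion
\[
f_0(\uu(x)\dg(y))=\sum_{m\ne0}\lambda(|m|)|m|^{-1/2}\mathcal W(my)e(mx),
\]
where the Whittaker function $\mathcal W$ is smooth and has no zeros in some interval $[y_0,\infty)$. Define a Schwartz function $w$ by $\int w(t)e(yt)\,dt=y^{1/2}W_1(y)/\mathcal W(yy_0)$, the right side being $0$ outside $[1,2]$. Then $\phi(g)=\int w(t)f_0(g\uu(t)\dg(y_0))\,dt$ has the required properties.
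\end{proof}

We call a probability measure $\nu$ on $X^k$ \emph{$\delta$-uniform} if
\[
\Big|\int\phi_1\otimes\dots\otimes\phi_k\,d\nu-\prod_j\int_X\phi_j\Big|\le\delta\prod_j\|\phi_j\|_\Lip
\]
for all $\phi_1,\dots,\phi_k$. Let $\nu_M(\alpha_1,\dots,\alpha_k)$ be the distribution of $(\Gamma\uu(x+\alpha_j)\dg(1/M))_{j\le k}$ for $x$ uniform in $\R/\Z$. It is invariant under the diagonal action of $\uu(t)$. We say that $\alpha\in\R$ is \emph{$M$-generic} if
\[
\|v\alpha\|>M^{-199/200}\quad\text{for all integers }1\le v\le M^{1/200}.
\]

\begin{lemma}\label{lemLMW}
There is $c_2>0$ such that $\nu_M(\alpha_1,\alpha_2)$ is $O(M^{-c_2})$-uniform whenever $\alpha_1-\alpha_2$ is $M$-generic.
\end{lemma}
\begin{proof}
In our notation, \cite[Theorem 1.1]{LMW22} provides $A,\kappa_1>0$ and a Sobolev norm $\mathcal S$ with the following property. Let $y$ lie in a fixed compact subset of $X^2$, let $R$ be large, and let $M\ge R^A$. Then either
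\begin{equation}\label{eqLMW}
\Big|\int_{-1}^0\Phi(y\uu(x)\dg(1/M))\,dx-\int_{X^2}\Phi\Big|\le\mathcal S(\Phi)R^{-\kappa_1}\quad\text{for all }\Phi\in C_c^\infty(X^2),
\end{equation}
or $y$ is within $R^A(\log M)^A/M$ of a periodic orbit of the diagonal $\SL_2(\R)$ of volume at most $R$.

We may assume that $M$ is large, $\alpha_2=0$ and $0\le\alpha_1<1$. Take $y=(\Gamma\uu(\alpha_1),\Gamma)$ and $R=M^c$ with $c$ small. If $(\Gamma g_1,\Gamma g_2)$ has a periodic orbit, then $g_1g_2^{-1}$ commensurates $\Gamma$. So $g_1g_2^{-1}=\gamma/\sqrt D$ for a primitive integral matrix $\gamma$ of determinant $D$, and the volume of the orbit is $\gg[\Gamma:\Gamma\cap\gamma\Gamma\gamma^{-1}]\ge D$. The second alternative would thus give $D\ll R$ and $\gamma/\sqrt D=\uu(\alpha_1)+O(M^{-499/500})$. Then $v=\gamma_{11}$ contradicts genericity.

Hence \eqref{eqLMW} holds. Given Lipschitz functions, cut them off smoothly at height $Z$ and mollify them at scale $1/Z$. The Sobolev norms are then $Z^{O(1)}$, and \eqref{eqLMW} applied to the cutoff controls the mass in the cusp. The total error is $O(Z^{-1}+Z^{O(1)}R^{-\kappa_1})$, and we take $Z$ to be a small power of $R$.
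\end{proof}

\subsection{Approximate groups}
An $L$-approximate group is a finite symmetric set $A\ni1$ such that $A^2$ is covered by $L$ left translates of $A$. Then $A^k$ is covered by $L^{k-1}$ of them. We use the weighted Balog--Szemer\'edi--Gowers theorem.

\begin{lemma}[{\cite[Lemma 1.4.1]{Tao15}}]\label{lemBSG}
Let $\nu$ be a symmetric probability measure on a finite group, let $L\ge2$, and suppose that $\|\nu*\nu\|_2>L^{-1}\|\nu\|_2$. Then there are an $L^{O(1)}$-approximate group $A$ and an element $g$ with $|A|\le L^{O(1)}\|\nu\|_2^{-2}$ and $\nu(gA)\ge L^{-O(1)}$.
\end{lemma}

\section{Proof of Theorem \ref{thmain}}

Put $U=q^{1/100}$. We call a pair $(m,n)$ of positive integers \emph{diagonal} if $(m,n)=k(u,v)$ with coprime $u,v\le U$. Moving the contour to $\Re s=-\frac15$, we find
\begin{align*}
\sum_{(k,q)=1}\frac{\lambda(uk)\tau(vk)}{k\sqrt{uv}}V_{\pm1}\Big(\frac{uvk^2}{q^2}\Big)&=\frac1{2\pi i}\int_{(2)}\frac{Z_{u,v}(1+2s)}{\sqrt{uv}}\Big(\frac{q^2}{uv}\Big)^s\gamma_\pm(s)\frac{ds}s\\
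&=\mm_q(u,v)+O(q^{-2/5+\ve}).
\end{align*}
So the diagonal pairs in \eqref{eqafe} give the main term of Theorem \ref{thmain}, up to $O(q^{-1/3})$.

In the other terms we detect the parity of $\chi$ by $\frac12(1\pm\chi(-1))$ and apply a smooth partition of unity. We separate the variables by the integral for $V_{\pm1}$ on the line $\Re s=\ve$. Since $\omega_q(t)=\omega_q(\ol t)$, we are led to the sums
\begin{equation}\label{eqE}
E_{M,N}=\frac1{\sqrt{MN}}\sum_{\substack{(mn,q)=1\\ (m,n)\text{ not diagonal}}}\lambda(m)\tau(n)W_1\Big(\frac mM\Big)W_2\Big(\frac nN\Big)\omega_q(\xi m\ol n)
\end{equation}
with $M,N\ge\frac12$ and $(\xi,q)=1$. The estimates below involve only a bounded number of derivatives of $W_1$ and $W_2$. As $E_{M,N}$ is bilinear in these functions and $\gamma_\pm$ decays exponentially, we may normalize those derivatives to be $O(1)$.

The next two theorems are proved in Sections \ref{secB} and \ref{secU}. Both are uniform in $\xi$, and in both $K=q^\kappa$.

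\begin{theorem}\label{thB}
There is an absolute $\kappa\in(0,10^{-4})$ such that $E_{M,N}\ll q^\ve K^{-1/4}$ for $M,N\le qK$.
\end{theorem}

\begin{theorem}\label{thU}
For every $\kappa\in(0,10^{-4})$ there is $\eta_1>0$ such that $E_{M,N}\ll q^{-\eta_1}$ if $\max(M,N)>qK$ and $MN\le q^2K^{1/2}$.
\end{theorem}

The terms with $MN>q^2K^{1/2}$ are negligible by the decay of $V_{\pm1}$, and $O(\log^2q)$ pairs $M,N$ remain. Theorem \ref{thmain} follows.

For $d\mid q$ we shall use the lattice
\[
\Lambda_d=\{(m,n)\in\Z^2:\xi m\equiv n\ (\mathrm{mod}\ d)\}
\]
of determinant $d$. If a diagonal pair $k(u,v)$ with $(k,q)=1$ lies in $\Lambda_d$, then so does $(u,v)$. Hence:
\begin{equation}\label{equnique}
\text{if $d>U^2$, at most one fraction $u/v$ occurs among these pairs.}
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor1}]
The terms of Theorem \ref{thmain} with $bu=av$, respectively $\iota bv=au$, give $\mm_q(a,b)+\delta_f\mm_q(b,a)$ if $a,b\le U$. Otherwise they are absent, and this quantity is $O(q^{-\eta})$ by \eqref{eqm}. In the other terms we insert \eqref{eqomega}. The divisors $d\le U^2$ contribute $O(U^4q^{\ve-1})$. Each $d>U^2$ occurs for at most two pairs $(u,v)$. It divides a nonzero integer $bu-av$ or $\iota bv-au$, so $d\le2\max(a,b)\max(u,v)$. Its contribution is therefore
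\[
\ll q^\ve\frac dq\max(u,v)^{-1/4}\ll q^\ve\Big(\frac{\max(a,b)}q\Big)^{1/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
For any $\psi\in\mathcal H$, the left side equals $\sum_{\xi^r\equiv1}\ol\psi(\xi)M_{f,E}(q;1,\xi)$, and $\xi=1$ gives the main term. If $\xi\not\equiv1$ and $\xi\equiv\pm u\ol v$, then $q$ divides a nonzero integer $u^r\mp v^r$, so $\max(u,v)\gg q^{1/r}$. Now use Theorem \ref{thmain}, \eqref{eqm}, and $\omega_q(t)\ll1/q$ for $t\not\equiv1$.
\end{proof}

\section{Balanced terms and closed horocycles}\label{secB}

\subsection{Independence of several shifts}

\begin{lemma}\label{lemPID}
Let $k\ge3$, and let $\nu$ be a probability measure on $X^k$ invariant under the diagonal action of $\uu(t)$. If all projections of $\nu$ to $k-1$ factors are $\delta$-uniform, then $\nu$ is $O_k(\delta^c)$-uniform, where $c=c(k)>0$.
\end{lemma}
\begin{proof}
Constants in this proof may depend on $k$. Subtracting means and taking real and imaginary parts, it suffices to bound $\int\Phi\,d\nu$ from above for $\Phi=\phi_1\otimes\dots\otimes\phi_k$, where the $\phi_j$ are real, $\int_X\phi_j=0$ and $\|\phi_j\|_\Lip\le1$.

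We shall choose integers $h$, $i_0=h+4$ and $i_1>i_0$ depending only on $k$. Then we take $R=\lfloor\delta^{-c'}\rfloor$, with $c'$ so small that all errors $\delta R^{O(1)}$ below are negligible. We may assume that $R$ is large. Put
\[
D=R^{1/(4k)},\qquad \sigma=D^{-c_0/3},\qquad \mathcal A_T\Phi(y)=\frac1T\int_0^T\Phi(y\uu(t))\,dt.
\]

\emph{Step 1: the bad set.} For $\mathbf s,\mathbf s'\in[-R^3,R^3]^{k-1}$, indexed by $2\le j\le k$, let
\[
\Phi_{\mathbf s,\mathbf s'}(y)=\prod_{j=2}^k\phi_j(y_j\uu(s_j))\phi_j(y_j\uu(s_j')).
\]
By \eqref{eqmix}, its Haar integral satisfies $I(\mathbf s,\mathbf s')\ll(1+|\mathbf s-\mathbf s'|)^{-c_0}$. With $H=R^h$, put
\[
\mathcal E(y)=\sup_{\mathbf s,\mathbf s'}|\mathcal A_H\Phi_{\mathbf s,\mathbf s'}(y)-I(\mathbf s,\mathbf s')|.
\]
For fixed $\mathbf s,\mathbf s'$, expand the square of this difference and apply the hypothesis and \eqref{eqmix}. Its $\nu$-integral is $\ll R^{O(1)}H^{-c_0}+\delta(RH)^{O(1)}$, with exponents independent of $h$. Up to $O(R^{-2})$, the supremum may be taken over a net of $R^{O(1)}$ points. Hence $\int\mathcal E\,d\nu\ll R^{-2}$ if $h$ is large enough.

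Let $\mathcal Y$ be the set of $y$ whose coordinates have height at most $R$ and which satisfy $\mathcal A_{R^i}\mathcal E(y)\le1/R$ for $i_0<i\le i_1$. By invariance and Markov's inequality, $\nu(\mathcal Y)=1-O(1/R)$. Let
\[
\mathcal B=\{y\in\mathcal Y:\ \mathcal A_{R^i}\Phi(y)\ge\sigma\text{ for all }i_0<i\le i_1\}.
\]
By the maximal ergodic theorem, $\Phi-\sigma$ has nonpositive integral over the set where $\inf_T\mathcal A_T\Phi<\sigma$. This set contains $\mathcal Y\setminus\mathcal B$, so
\[
\int\Phi\,d\nu\le\sigma+\nu(\mathcal B)+O(1/R).
\]
It remains to prove that $\nu(\mathcal B)\ll1/R$.

\emph{Step 2: boxes.} The points of $X$ of height at most $R$ are covered by $O(R)$ charts
\[
(\alpha,\beta,\gamma)\mapsto x\,\lo(\gamma)\dg(e^\beta)\uu(\alpha),\qquad(\alpha,\beta,\gamma)\in[0,1)^3,
\]
which need not be injective. Fix a chart for each factor. A \emph{box of level $i$} is obtained by restricting each $\beta_j$ to an $R$-adic interval of length $R^{-i}$, and each $\gamma_j$ to one of length $R^{-2i}$. It splits into $R^{3k}$ boxes of level $i+1$, its children.

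In each factor, the $R^{-2i}$-neighbourhood of a box of level $i$ has Haar measure $O(R^{-3i})$. Applying the hypothesis to Lipschitz majorants in the first two factors, we see that the box has $\nu$-measure $O(R^{-6i})$ for $i\le i_1$.

We claim that, for $i_0\le i<i_1$, at most $R^4$ children of a box of level $i$ meet $\mathcal B$. This gives $\nu(\mathcal B)\ll R^{k+3ki_0+4i_1-6i_1}$, which suffices if $i_1$ is large enough.

\emph{Step 3: shearing.} Put $L=R^i$ and $T=RL$. Fix a point $z\in\mathcal B$ of the box, with coordinates $\alpha_j^0,\beta_j^0,\gamma_j^0$. Any point $y$ of the box has
\[
y_j=z_j\uu(-\alpha_j^0)\lo(\gamma_j')\dg(e^{\beta_j'})\uu(\alpha_j),
\]
where $\beta_j'=\beta_j-\beta_j^0\ll L^{-1}$ and $\gamma_j'=e^{\beta_j^0}(\gamma_j-\gamma_j^0)\ll L^{-2}$. Put $p_j(t)=\alpha_j-\alpha_j^0+\beta_j't-\gamma_j't^2$. From $\dg(e^\beta)\uu(t)=\uu(e^\beta t)\dg(e^\beta)$ and
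\[
\lo(\gamma)\uu(s)=\uu\Big(\frac s{1+\gamma s}\Big)\begin{pmatrix}(1+\gamma s)^{-1}&0\\ \gamma&1+\gamma s\end{pmatrix},
\]
we see that $y_j\uu(t)$ is within $O(R^3/L)$ of $z_j\uu(t+p_j(t))$ for $0\le t\le T$. Moreover $p_j(t)\ll R^2$ and $\frac d{dt}p_j(t)\ll R/L$ for $t\ll T$. Define
\[
\mathbf s_y(t)=(p_j(t)-p_1(t))_{2\le j\le k},\qquad\Psi_y(t)=\prod_{j=2}^k\phi_j\big(z_j\uu(t+p_j(t)-p_1(t))\big).
\]
Taking $t+p_1(t)$ as the new variable, we obtain
\begin{equation}\label{eqshear}
\mathcal A_T\Phi(y)=\frac1T\int_0^T\phi_1(z_1\uu(t))\Psi_y(t)\,dt+O(1/R).
\end{equation}

\emph{Step 4: almost orthogonality.} Let $y,y'$ lie in the box. On an interval of length $H$, the vectors $\mathbf s_y,\mathbf s_{y'}$ vary by $O(1/R)$. Since $z\in\mathcal Y$,
\begin{align*}
\frac1T\int_0^T\Psi_y\Psi_{y'}\,dt&=\frac1T\int_0^T\mathcal A_H\Phi_{\mathbf s_y(t),\mathbf s_{y'}(t)}(z\uu(t))\,dt+O(1/R)\\
&=\frac1T\int_0^TI(\mathbf s_y(t),\mathbf s_{y'}(t))\,dt+O(1/R).
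\end{align*}
Put $\mathbf c(y)=(T(\beta_j'-\beta_1'),T^2(\gamma_j'-\gamma_1'))_{2\le j\le k}\in\R^{2k-2}$. If $|\mathbf c(y)-\mathbf c(y')|\ge D$, then some component of $\mathbf s_y-\mathbf s_{y'}$ is a polynomial in $t/T$ of degree at most $2$ with a coefficient $\gg D$. As $c_0<\frac12$, the last display is then $O(D^{-c_0})$.

Suppose that $n$ points of $\mathcal B$ in the box have $D$-separated vectors $\mathbf c(y)$. Summing \eqref{eqshear} over them and applying Cauchy's inequality gives
\[
(n\sigma/2)^2\le n+O(n^2D^{-c_0}),
\]
so $n\ll\sigma^{-2}\le D$. Thus the vectors $\mathbf c(y)$, for $y\in\mathcal B$ in the box, lie in $O(D)$ balls of radius $D$. There are $R^3$ choices for the intervals of level $i+1$ containing $\beta_1$ and $\gamma_1$. Given these and the ball, there are $O(D^{2k-2})$ choices for the other intervals. Hence $O(R^3D^{2k-1})$ children meet $\mathcal B$, which proves the claim.
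\end{proof}

By induction, Lemmas \ref{lemLMW} and \ref{lemPID} give the following.

\begin{lemma}\label{lemk}
For each $k\ge2$ there is $c_k>0$ such that $\nu_M(\alpha_1,\dots,\alpha_k)$ is $O_k(M^{-c_k})$-uniform whenever all $\alpha_i-\alpha_j$ with $i\ne j$ are $M$-generic.
\end{lemma}

\subsection{Initial treatment}
We turn to Theorem \ref{thB}, so that $M,N\le qK$. Let $E_d$ be the sum \eqref{eqE} with $\omega_q(\xi m\ol n)$ replaced by the indicator function of $\Lambda_d$. By \eqref{eqomega} and $\vp^*(q)\gg q^{1-\ve}$, it suffices to show that
\begin{equation}\label{eqgoal}
\frac dqE_d\ll q^\ve K^{-1/4}\qquad\text{for every }d\mid q.
\end{equation}

M\"obius inversion of the condition $(mn,q)=1$ leads to the $\tau(q)^2$ lattices
\[
\Lambda=\{(m,n)\in\Lambda_d:\ l_1\mid m,\ l_2\mid n\},\qquad l_1,l_2\mid q.
\]
Let $F$ be as in Lemma \ref{lemF}, and put $G(y)=N^{-1/2}\sum_n\tau(n)W_2(n/N)e(ny)$. Then
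\[
\Sigma(\Lambda):=\frac1{\sqrt{MN}}\sum_{(m,n)\in\Lambda}\lambda(m)\tau(n)W_1\Big(\frac mM\Big)W_2\Big(\frac nN\Big)=\E\,F(x)G(y),
\]
where $\E$ is the average over $(x,y)$ in the annihilator $\Lambda^\perp\subset(\R/\Z)^2$. This finite group contains $(-\xi/d,1/d)$. So each of $x$ and $y$ is uniformly distributed on a subgroup of $\R/\Z$ of order at least $d$. If a trigonometric polynomial $P$ has its frequencies in an interval of length $L$, Cauchy's inequality therefore gives
\begin{equation}\label{eqLS}
\E|P(x)|^2,\ \E|P(y)|^2\le\Big(1+\frac Ld\Big)\int_0^1|P|^2.
\end{equation}

Since $F$ is bounded, $\Sigma(\Lambda)\ll q^\ve(qK/d)^{1/2}$. By \eqref{eqline} and \eqref{equnique}, the diagonal pairs with $(mn,q)=1$ contribute $O(q^\ve)$ if $d>U^2$, and $O(q^\ve U^2)$ otherwise. This proves \eqref{eqgoal} for $d\le qK^{-2}$.

Next suppose that $\min(M,N)\le qK^{-4}$. If the points of $\Lambda_d$ in $[1,2M]\times[1,2N]$ lie on one line through the origin, then $E_d\ll q^\ve U^{-1/4}$ by \eqref{eqline}. Otherwise there are $O(MN/d)$ such points, and each $m$ occurs $O(qK/d)$ times. H\"older's inequality and \eqref{eq4} give
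\[
\frac dqE_d\ll\frac{q^\ve d}{q\sqrt{MN}}\Big(\frac{MqK}d\Big)^{1/4}\Big(\frac{MN}d\Big)^{3/4}=q^\ve\Big(\frac{M^2NK}{q^3}\Big)^{1/4}\le q^\ve K^{-1/4}.
\]
From now on we may assume that
\[
qK^{-2}<d\le q,\qquad qK^{-4}<M,N\le qK.
\]

\subsection{The case of a short vector}
Suppose that $\Lambda_d$ contains a nonzero vector $(u,v)$ with $|u|,|v|\le U$. We take it primitive in $\Lambda_d$, and note that $uv\ne0$. Each pair $(m,n)$ in our sums satisfies $vm-un=hd$ with an integer $h\ll UK^3$. Since $d>2U^2$, a pair with $(mn,q)=1$ is diagonal exactly when $h=0$.

Fix $h\ne0$ and $\Lambda$. The corresponding points of $\Lambda$, if there are any, form a progression $(m_0,n_0)+l\Z(u,v)$ with an integer $l\ge1$. If $l>q^{1/4}$, only $O(Nq^{-1/4})$ of them occur. They contribute $O(q^{-1/8+\ve})$ to $\Sigma(\Lambda)$ by Cauchy's inequality.

If $l\le q^{1/4}$, write $\tau(n)=2\sum_{r\mid n}w(r/\sqrt n)$, where $w$ is smooth, vanishes on $[2,\infty)$, and satisfies $w(x)+w(1/x)=1$. For each $r\le3\sqrt N$, the condition $r\mid n$ either cannot hold or makes $m$ run over a residue class to a modulus at most $rlU$. After substituting $n=(vm-hd)/u$ in the weights, we apply Lemma \ref{lemAP} with $Z=UK^5$. The contribution is
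\[
\ll q^\ve(MN)^{-1/2}N^{3/4}(lU)^{1/2}U^2K^{10}\ll q^{-1/8}U^{5/2}K^{13}.
\]
Summing over $h$ and $\Lambda$, we get $E_d\ll q^{-9/100+\ve}K^{16}$, which implies \eqref{eqgoal}.

\subsection{The case of no short vector}
Suppose that there is no such vector. Then $\Lambda_d$ contains no diagonal pair with $(mn,q)=1$, and it suffices to bound $\Sigma(\Lambda)$. Put $\alpha=-\xi/d$ and $J=\lfloor K^8\rfloor$. We have $\|v\alpha\|>U/d$ for $1\le v\le U$, so $j\alpha$ is $M$-generic for $0<|j|\le J$. By translation invariance,
\begin{equation}\label{eqshift}
\Sigma(\Lambda)=\E\,\frac1J\sum_{j=1}^JF(x+j\alpha)G\Big(y+\frac jd\Big).
\end{equation}

We first show that $G$ has few local patterns. Apply the Voronoi formula for $\tau$ to $W_2(x)e(N\theta x)$. For $(h,c)=1$ it gives
\[
G\Big(\frac hc+\theta\Big)=\mathcal G\Big(\frac{\ol h}c,\frac c{\sqrt N},N\theta\Big),
\]
where the function $\mathcal G$ depends only on $W_2$. By \eqref{eqH}, its first derivatives are $O(K^{C})$, with $C$ absolute, on
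\[
\Omega=[0,1]\times[K^{-5},1]\times[-2K^{11},2K^{11}].
\]
By Dirichlet's theorem, write $y=h/c+\theta$ with $c\le\sqrt N$ and $|\theta|\le1/(c\sqrt N)$. The proportion of $y$ with $c<K^{-5}\sqrt N$ is
\[
\ll\sum_{c<K^{-5}\sqrt N}c\Big(\frac1{c\sqrt N}+\frac1d\Big)\ll K^{-5}.
\]
Since $\E|G(y)|^2\ll q^\ve K^3$ by \eqref{eqLS}, these $y$ contribute $O(q^\ve K^{-1})$ to \eqref{eqshift}.

For the other $y$, all the points $(\ol h/c,c/\sqrt N,N\theta+jN/d)$ with $j\le J$ lie in $\Omega$. We round the three parameters $\ol h/c$, $c/\sqrt N$, $N\theta$ to a grid of mesh $K^{-C-1}$. This gives a set $\mathcal P\subset\mathbb C^J$ of $O(K^{C_1})$ vectors, with $C_1$ independent of $\kappa$, such that each remaining $y$ has some $\mathbf w(y)\in\mathcal P$ with
\[
G(y+j/d)=w_j(y)+O(1/K)\qquad(1\le j\le J).
\]
For nonzero $\mathbf w\in\mathcal P$ put
\[
|\mathbf w|^2=\frac1J\sum_j|w_j|^2,\qquad P_{\mathbf w}(x)=\frac1{J|\mathbf w|}\sum_jw_jF(x+j\alpha).
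\]
The mean square of $|\mathbf w(y)|$ is $O(q^\ve K^3)$. So for any integer $r\ge1$, H\"older's inequality and \eqref{eqLS}, applied to $P_{\mathbf w}^r$, give
\begin{equation}\label{eqHolder}
\Sigma(\Lambda)\ll_rq^\ve K^{-1}+q^\ve K^{3/2}\Big(K^3\sum_{\mathbf w\ne0}\int_0^1|P_{\mathbf w}(x)|^{2r}\,dx\Big)^{1/(2r)}.
\end{equation}

Expand the last integral as a sum over $(j_1,\dots,j_{2r})$. If some value occurs exactly once in the tuple, Lemmas \ref{lemF} and \ref{lemk} show that the integral of the product of the shifts of $F$ and $\ol F$ is $O_r(M^{-c})$, where $c=\min(c_2,\dots,c_{2r})$. Since $\sum_j|w_j|\le J|\mathbf w|$, these tuples contribute $O_r(M^{-c})$. The other tuples contribute $O_r(J^{-r})$, because $\sum_j|w_j|^s\le(J|\mathbf w|^2)^{s/2}$ for $s\ge2$.

Fix $r\ge C_1+3$, and then fix $\kappa$ so small that $M^{-c}\le J^{-r}$. The second term of \eqref{eqHolder} is now
\[
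\ll q^\ve K^{3/2}(K^rK^{-8r})^{1/(2r)}=q^\ve K^{-2}.
\]
This proves \eqref{eqgoal} and Theorem \ref{thB}.

\section{Unbalanced terms}\label{secU}
Theorem \ref{thU} rests on the following estimate, which saves a power over the bound $q\|\alpha\|_2\|\beta\|_2$ given by Parseval's identity.

\begin{theorem}\label{thK}
For every $\delta\in(0,1)$ there is $\eta_2>0$ with the following property. Let $q\ge1$ and $(\xi,q)=1$. Let $\alpha_m,\beta_n$ be supported on $[1,q^{1-\delta}]$, with $\alpha_m=0$ unless $(m,q)=1$. Then
\[
\sum_{m,n}\alpha_m\beta_nS(m,\ol\xi n;q)\ll_\delta q^{1-\eta_2}\|\alpha\|_2\|\beta\|_2.
\]
\end{theorem}

In its proof we write $\Z_q=\Z/q\Z$ and $H=\lfloor q^\delta/10\rfloor$. Let $\varrho>0$ be sufficiently small in terms of $\delta$, and let $q$ be large in terms of both. The notation $Y\lesssim Z$ means $Y\le q^{C\varrho}Z$ with $C$ depending only on $\delta$. In particular $\tau(q)\lesssim1$. A set $J$ of integers in $[-H,H]$ is \emph{dense} if $|J|\gtrsim H$.

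\subsection{Growth in $\SL_2(\Z_q)$}

\begin{lemma}\label{lemG}
Let $A\subset\SL_2(\Z_q)$ be an $L$-approximate group with $L\lesssim1$. If $A$ contains $\uu(J_1)$ and $\lo(\xi J_2)$ for dense sets $J_1,J_2$, then $|A|\gtrsim q^3$.
\end{lemma}
\begin{proof}
For subsets of $\Z_q$, write $B\prec B'$ if $B$ is covered by $\lesssim1$ translates of $B'$. Put
\[
\mathcal X=\{x\in\Z_q:\uu(x)\in A^2\},\qquad V=Ae_1,\qquad e_1=(1,0)^T.
\]
Then $\mathcal X=-\mathcal X\supset J_1$. The stabilizer of $e_1$ is $\uu(\Z_q)$, so $|A|\le|V||\mathcal X|$. Covering $A^4$ by left translates of $A$ shows that $\mathcal X+\mathcal X\prec\mathcal X$.

\emph{Step 1: avoiding large divisors of $q$.} Let $\mathbf x,\mathbf y$ be vectors over $\Z_q$, and let $g=\gcd(\mathbf x,\mathbf y,q)$. The integers $j$ with $\gcd(\mathbf x+j\mathbf y,q)=t$ lie in one class modulo $t/g$. Hence
\begin{equation}\label{eqesc}
\gcd(\mathbf x+j\mathbf y,q)\le D\gcd(\mathbf x,\mathbf y,q)
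\end{equation}
for all but $\tau(q)(2H/D+1)$ integers $|j|\le H$. Fix $D\lesssim1$ such that this number is at most $\frac1{100}\min(|J_1|,|J_2|)$.

Let $v,w\in\Z_q^2$ be primitive, that is, nonzero modulo every prime factor of $q$. The four coefficient matrices of the polynomial $\uu(j)\lo(\xi j')$ span all $2\times2$ matrices. So the coefficients of $\det(v,\uu(j)\lo(\xi j')w)$ generate the unit ideal. Two applications of \eqref{eqesc} show that this determinant has gcd at most $D^2$ with $q$ for at least $98\%$ of $(j,j')\in J_1\times J_2$.

\emph{Step 2: $|A|\lesssim|\mathcal X|^3$.} It suffices to prove $|V|^3\lesssim|A|^2$, an inequality of Larsen--Pink type (cf.\ \cite{BGT11}). Call a triple of primitive vectors good if each of its three determinants has gcd at most $D^2$ with $q$. By Step 1 and averaging, there are $g_1,g_2\in A^2$ such that at least half of the triples in $V\times g_1V\times g_2V$ are good.

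Fix $x_0\in J_1$ with $(x_0,q)\le D$. For $v=ge_1$ with $g\in\SL_2(\Z_q)$, put
\[
P(v)=g\uu(x_0)g^{-1}=I+x_0\begin{pmatrix}-v_1v_2&v_1^2\\-v_2^2&v_1v_2\end{pmatrix}.
\]
The equation $P(v)=P(e_1)$ forces $v_1^2\equiv1$ and $v_2\equiv0$ modulo $q/(x_0,q)$. By conjugation, all fibres of $P$ have size $\lesssim1$. We map our good triples $(v,w,z)$ to
\[
(g,g')=(P(v)P(w),P(v)P(z))\in A^{10}\times A^{10}.
\]
It is enough to show that $(g,g')$ leaves $\lesssim1$ possibilities for $P(v)$.

Conjugating, we may assume that one good triple in the fibre is $(e_1,w,z)$. For any other triple $(v',w',z')$ in the fibre, write $P(v')=\uu(x_0)+\left(\begin{smallmatrix}y_1&y_2\\y_3&-y_1\end{smallmatrix}\right)$. We have $P(v')^{-1}=2I-P(v')$, and $P(v')^{-1}g$, $P(v')^{-1}g'$ have trace $2$. Together with $\det P(v')=1$, this gives
\begin{align*}
(g_{11}-g_{22})y_1+g_{21}y_2+g_{12}y_3&=0,\\
(g'_{11}-g'_{22})y_1+g'_{21}y_2+g'_{12}y_3&=0,\\
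y_1^2+(x_0+y_2)y_3&=0.
\end{align*}
Here $g_{11}-g_{22}=-x_0w_2(2w_1+x_0w_2)$ and $g_{21}=-x_0w_2^2$, and likewise for $g'$ with $z$. So the linear system in $y_1,y_2$ has determinant
\[
\Delta=2x_0^2w_2z_2\det(w,z),
\]
and $(\Delta,q)\lesssim1$ because the triple is good. By Cramer's rule, $\Delta y_1$ and $\Delta y_2$ are fixed multiples of $y_3$. The third equation then gives $y_3(\ell y_3+x_0\Delta^2)=0$ for a fixed $\ell$.

If $(y_3,q)=t$, then $y_3/t$ solves the linear congruence $\ell t(y_3/t)\equiv-x_0\Delta^2\pmod{q/t}$, which has at most $(x_0\Delta^2,q)$ solutions. Thus there are $\lesssim1$ values of $y_3$, and for each of them at most $(\Delta,q)^2$ values of $(y_1,y_2)$. This completes Step 2.

\emph{Step 3: dilates of $\mathcal X$.} Let $\mathcal C$ be the set of lower left entries $c$ of elements of $A^5$ that satisfy $(c,q)\le D^3$. Choose such an element $g_c$ for each $c$. The matrix $\uu(x)g_c\uu(x')$ determines $c$, $cx$ and $cx'$, and it lies in $A^9$ if $x,x'\in\mathcal X$. Hence
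\begin{equation}\label{eqC}
|\mathcal C||\mathcal X|^2\lesssim|A|,
\end{equation}
and $|\mathcal C|\lesssim|\mathcal X|$ by Step 2.

The set $J_3=\{j\in J_2:(j,q)\le D\}$ is dense. Fix $j_0\in J_3$ and put $t=\xi^2j_0$. For $j\in J_3$, $x\in\mathcal X$ and $k\in J_1$, the lower left entry of $\lo(\xi j_0)\uu(x+k)\lo(\xi j)\in A^5$ is
\[
\xi(j_0+j)+tj(x+k).
\]
By \eqref{eqesc} and averaging, for each $j$ there is a $k$ such that this entry lies in $\mathcal C$ for at least half of all $x\in\mathcal X$. So a translate of $tj\mathcal X$ meets $\mathcal C$ in a set $\mathcal C_j$ with $|\mathcal C_j|\gtrsim|\mathcal X|$.

By Cauchy's inequality, $\sum_{j,j'}|\mathcal C_j\cap\mathcal C_{j'}|\gtrsim|J_3|^2|\mathcal X|$. Therefore there are $j_*\in J_3$ and a dense set $J_4\subset J_3$ with $|\mathcal C_j\cap\mathcal C_{j_*}|\gtrsim|\mathcal X|$ for $j\in J_4$. For such $j$ we obtain $Z\subset\mathcal X$ with $|Z|\gtrsim|\mathcal X|$ and $tj(Z-Z)\subset tj_*(\mathcal X+\mathcal X)$. Since $|\mathcal X+Z|\lesssim|Z|$, Ruzsa's covering lemma gives $\mathcal X\prec Z-Z$. Thus $tj\mathcal X\prec tj_*\mathcal X$, and we may cancel $t$ because $(t,q)\le D$. Taking differences,
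\begin{equation}\label{eqdil}
j\mathcal X\prec j_*\mathcal X\qquad\text{for all }j\in J_5:=J_4-J_4.
\end{equation}

\emph{Step 4: conclusion.} Let $k_0$ and $k_1$ be the least and the greatest positive elements of $J_5$. Then $k_0\lesssim1$ and $H\lesssim k_1\le2H$. Some block of $\lfloor k_1/k_0\rfloor$ consecutive integers contains $\gtrsim H$ elements of $J_4$. So $\mathcal D=J_5\cap[0,k_1/k_0-1]$ has $\gtrsim H$ elements.

Put $r=\lceil2/\delta\rceil$, so that $H^r\ge q$. The integers
\[
s=\sum_{i=0}^{r-1}d_ik_1^ik_0^{r-1-i}\qquad(d_i\in\mathcal D)
\]
are distinct, as one sees by comparing the highest digits that differ, and they lie in $[0,(2H)^r]$. They therefore occupy $\gtrsim q$ classes modulo $q$. Each is a sum of $r$ products of $r$ elements of $J_5$. So \eqref{eqdil} gives $s\mathcal X\prec B$, where $B=j_*^r\mathcal X$. In particular $|B+sJ_1|\lesssim|B|$.

By Cauchy's inequality, for each such $s$ the equation $b+sj=b'+sj'$ has $\gtrsim|B||J_1|^2$ solutions with $b,b'\in B$ and $j,j'\in J_1$. Summing over $s$ modulo $q$,
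\[
q|B||J_1|^2\lesssim q|B||J_1|+|B|^2\sum_{j\ne j'}(j-j',q)\lesssim q|B||J_1|+|B|^2|J_1|^2.
\]
As $\varrho$ is small in terms of $\delta$, the first term on the right can be dropped. Hence $|\mathcal X|\ge|B|\gtrsim q$. Since $|\mathcal C|\gtrsim|\mathcal X|$, the lemma follows from \eqref{eqC}.
\end{proof}

\subsection{Proof of Theorem \ref{thK}}
Let $\mu_1$ and $\mu_2$ be the distributions of $\uu(j)$ and $\lo(\xi j)$, for $j$ uniform among the integers $|j|\le H/2$. Put $\nu_0=\mu_1*\mu_2*\mu_2*\mu_1$ and $\nu_{i+1}=\nu_i*\nu_i$. Since $q^{-3/2}\le\|\nu_i\|_2\le1$, there is $i\le2/\varrho$ with $\|\nu_{i+1}\|_2>q^{-\varrho}\|\nu_i\|_2$. Let $A_0$ be the approximate group given by Lemma \ref{lemBSG} for $\nu_i$.

The measure $\nu_i$ has $\mu_2*\mu_1$ as a right factor. So some left translate of $A_0$ contains $\lo(\xi j')\uu(j)$ for $\gtrsim H^2$ pairs $(j,j')$. Fixing a popular $j'$ and taking quotients, we get $\uu(J_1)\subset A_0^2$ for a dense set $J_1$. Fixing a popular $j$, we get $\uu(-j)\lo(\xi J_2)\uu(j)\subset A_0^2$ for a dense set $J_2$. Lemma \ref{lemG} applies to $\uu(j)A_0^2\uu(-j)$. It gives $|A_0|\gtrsim q^3$, whence
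\begin{equation}\label{eqflat}
\|\nu_i\|_2^2\lesssim q^{-3}.
\end{equation}

Let $\mathbb P^1(\Z_q)$ be the set of primitive vectors modulo units. Let $\mathcal V_q$ be the space of functions on it that sum to zero on every fibre of the maps to $\mathbb P^1(\Z_{q/p})$, for all primes $p\mid q$. For $(m,q)=1$ it contains the function $[x:1]\mapsto e(mx/q)$, extended by zero, so $\dim\mathcal V_q\ge\vp(q)$. We have $L^2(\mathbb P^1(\Z_q))\cong\bigoplus_{d\mid q}\mathcal V_d$. The group $\mathrm{PGL}_2(\Z_q)$ has $\tau(q)$ orbits on pairs of points, indexed by the gcd of $q$ and the determinant. Hence its representation $\pi$ on $\mathcal V_q$ is irreducible.

The map $\SL_2(\Z_q)\to\mathrm{PGL}_2(\Z_q)$ has kernel of order at most $2\tau(q)$. By Plancherel's formula and \eqref{eqflat}, the operator norm of $\pi(\nu_i)$ satisfies
\[
\vp(q)\|\pi(\nu_i)\|^2\le2\tau(q)q^3\|\nu_i\|_2^2\lesssim1.
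\]
So $\|\pi(\nu_i)\|\le q^{-1/4}$. With $T=\pi(\mu_2)\pi(\mu_1)$ we have $\pi(\nu_i)=(T^*T)^{2^i}$. Therefore $\|T\|\le q^{-\eta_2}$ for some $\eta_2=\eta_2(\delta)>0$.

Define functions on $\mathbb P^1(\Z_q)$, extended by zero, by
\[
F_\alpha([x:1])=\sum_m\alpha_me\Big(\frac{mx}q\Big),\qquad G_\beta([1:y])=\sum_n\beta_ne\Big(\frac{\ol\xi ny}q\Big).
\]
The bilinear form in Theorem \ref{thK} is $\sum_{\mathbb P^1}F_\alpha G_\beta$. Averaging $F_\alpha$ over $\mu_1$ multiplies $\alpha_m$ by the mean of $e(jm/q)$. This mean is real and at least $\frac12$, since $|jm/q|\le\frac1{20}$. So $F_\alpha$ is the $\mu_1$-average of some $F_{\alpha'}\in\mathcal V_q$ with $\|\alpha'\|_2\le2\|\alpha\|_2$. In the same way $G_\beta$ is the $\mu_2$-average of some $G_{\beta'}$ with $\|\beta'\|_2\le2\|\beta\|_2$. As $\mu_2$ is symmetric,
\[
\Big|\sum_{\mathbb P^1}F_\alpha G_\beta\Big|=\Big|\sum_{\mathbb P^1}(TF_{\alpha'})G_{\beta'}\Big|\le4q^{1-\eta_2}\|\alpha\|_2\|\beta\|_2.
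\]
This proves Theorem \ref{thK}.

\subsection{Proof of Theorem \ref{thU}}
A diagonal pair $k(u,v)$ in the support of the weights now has $\max(u,v)\gg K$. By \eqref{eqomega}, \eqref{eqline} and \eqref{equnique}, restoring the diagonal pairs to $E_{M,N}$ costs $O(q^\ve K^{-1/4})$. The resulting sum is
\[
\frac1{\vp^*(q)}\ssum_{\chi\bmod q}\chi(\xi)\Big(\sum_m\frac{\lambda(m)\chi(m)}{\sqrt M}W_1\Big(\frac mM\Big)\Big)\Big(\sum_n\frac{\tau(n)\ol\chi(n)}{\sqrt N}W_2\Big(\frac nN\Big)\Big).
\]

Suppose that $M>qK$, so that $N\le qK^{-1/2}$. Let $g(\chi)$ be the Gauss sum. We expand $\chi(m)$ in additive characters and apply \eqref{eqV} with $W=W_1$. The $m$-sum becomes
\[
\frac{g(\chi)^2}q\sum_\pm\sum_m\ol\chi(\pm m)\frac{\sqrt M}q\lambda(m)\mathring W_\pm\Big(\frac{mM}{q^2}\Big),
\]
and the terms with $m>qK^{-1/2}$ are negligible by \eqref{eqH}. If instead $N>qK$, we replace $\chi$ by $\ol\chi$ and transform the $n$-sum. The extra term in the Voronoi formula disappears there, since $\chi$ is nonprincipal. In both cases we obtain two sums of the form
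\[
\frac1{q\vp^*(q)}\sum_{(mn,q)=1}\alpha_m\beta_n\ssum_{\chi\bmod q}g(\chi)^2\ol\chi(\xi'mn),
\]
where $(\xi',q)=1$, the sequences are supported on $[1,2qK^{-1/2}]$, and $\|\alpha\|_2,\|\beta\|_2\ll q^\ve$.

For $(t,q)=1$, formula \eqref{eqomega} gives
\[
\ssum_{\chi\bmod q}g(\chi)^2\ol\chi(t)=\sum_{dl=q}\mu(l)\vp(d)\sum_{\substack{x,y\in\Z_q^\times\\xy\equiv t\ (\mathrm{mod}\ d)}}e\Big(\frac{x+y}q\Big)=\sum_{\substack{dl=q\\(d,l)=1}}\mu(l)\vp(d)S(1,\ol l^{\,2}t;d).
\]
Indeed, if a prime $p$ divides $(d,l)$, the shift $x\mapsto x+q/p$ shows that the inner sum vanishes. Otherwise it factors by the Chinese remainder theorem.

It remains to bound, for each such $d$ and a unit $\xi_d$ modulo $d$,
\[
\frac d{q^2}\Big|\sum_{(mn,q)=1}\alpha_m\beta_nS(m,\ol{\xi_d}n;d)\Big|.
\]
If $l\le K^{1/4}$, the supports lie in $[1,d^{1-\kappa/5}]$. Theorem \ref{thK}, with modulus $d$ and $\delta=\kappa/5$, bounds this expression by $O(q^{-\eta_2+\ve})$. If $l>K^{1/4}$, we open the Kloosterman sum and apply Cauchy's inequality and Parseval's identity modulo $d$. Each residue class contains at most $l$ points of either support, so the double sum is at most $dl\|\alpha\|_2\|\beta\|_2$. The expression is then $O(q^\ve K^{-1/4})$. This proves Theorem \ref{thU}, and with it Theorem \ref{thmain}.

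\end{document}
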